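\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\eps}{\varepsilon}

\title[Generic phases in odd and even dimensions]{Curved Kakeya sets and H\"ormander operators for generic phases in odd and even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study generic H\"ormander phases in $\R^n$. From the recently announced Kakeya theorem for straight lines we deduce that, for every $n\ge3$ and a residual set of phases, all curved Kakeya sets have packing dimension $n$. Without using that theorem, we determine how much genericity improves the $L^p$ theory of H\"ormander operators, up to a constant factor. For a phase of signature $\sigma$ write $p=2+8/(\sigma+2n-2+\gamma)$. The sharp universal range has $\gamma=0$ for odd $n$ and $\gamma=1$ for even $n$. Guo, Liu and Xi improved it for generic definite phases in odd dimensions, with a value of $\gamma$ that tends to zero superexponentially. We prove that $\gamma=(n-3)/77$ is admissible for an open dense set of phases of every signature when $n\ge7$. This goes beyond the universal range in all even dimensions $n\ge82$. We also prove that generic definite phases require $\gamma\le n/2$, whereas the restriction exponent corresponds to $\gamma=n-1$.
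\end{abstract}

\maketitle

\section{Introduction}

\subsection{Curved Kakeya sets}

The wave packets of an oscillatory integral operator travel along curves determined by its phase, and the way these curves can overlap limits the $L^p$ bounds of the operator. Throughout, $n\ge3$, $m=n-1$ and $\x=(x,t)\in\R^m\times\R$. We put $P_\eps=\{(x,t;y):|x|,|t|,|y|\le\eps\}$, where $y\in\R^m$, and we fix $0<\eps_0<1$.

\begin{definition}[H\"ormander phase function]
A real function $\phi\in C^\infty(P_{\eps_0})$ is a H\"ormander phase if the following hold at every point.
\begin{itemize}
\item[$(H_1)$] The matrix $\nabla_\x\nabla_y\phi$ has rank $m$.
\item[$(H_2)$] If $e\in\R^n\setminus\{0\}$ and $(e\cdot\nabla_\x)\nabla_y\phi=0$, then $(e\cdot\nabla_\x)\nabla_y^2\phi$ is invertible.
\end{itemize}
The \emph{signature} $\sigma$ is the absolute value of the difference between the numbers of positive and negative eigenvalues of the matrix in $(H_2)$. The phase is \emph{definite} if $\sigma=m$. The H\"ormander phases form an open subset $\mathbf H$ of the Fr\'echet space $C^\infty(P_{\eps_0})$.
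\end{definition}

\begin{definition}[Curved Kakeya set]
Let $0<\eps_\phi\le\eps_0$. A \emph{Kakeya curve} with direction $y$ is a level set of $\x\mapsto\nabla_y\phi(\x;y)$ in $\{|x|,|t|<\eps_\phi\}$. A set in $\R^n$ is a \emph{curved Kakeya set} associated with $(\phi,\eps_\phi)$ if, for every $|y|<\eps_\phi$, it contains a Kakeya curve with direction $y$ that meets $\{t=0\}$.
\end{definition}

\subsection{The dimension of generic curved Kakeya sets}

For special phases, a curved Kakeya set can lie in a submanifold of dimension $\lceil\frac{n+1}2\rceil$, and this is the worst case \cite{Bo91,Wi,BG}. Guo, Liu and Xi \cite{GLX} proved that for odd $n$ and an open dense set of phases the Hausdorff dimension is at least $\frac{n+1}2+d_n$, with $0<d_n<\frac12$. Our first result says that, as measured by packing dimension, a generic phase allows no compression at all.

\begin{theorem}\label{thm Kakeya}
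For every $n\ge3$ there is a residual set $\mathbf R\subset\mathbf H$ with the following property. For each $\phi\in\mathbf R$ there is $\eps_\phi>0$ such that every curved Kakeya set associated with $(\phi,\eps_\phi)$ has packing dimension $n$. In particular, every bounded such set has upper Minkowski dimension $n$.
\end{theorem}

The proof uses the Kakeya theorem for straight lines in all dimensions, stated below as Theorem \ref{thm lines}, which comes from the recent preprint \cite{OA}. No other result in this paper depends on that preprint.

\subsection{H\"ormander's oscillatory integral operators}

For a smooth amplitude $a$ supported in $P_{\eps_\phi}$, let
\[
T_\lambda f(\x)=\int_{\R^m}e^{i\lambda\phi(\x;y)}a(\x;y)f(y)\,dy.
\]
H\"ormander's problem is to find the exponents $p$ for which
\begin{equation}\label{eq main}
\|T_\lambda f\|_{L^p(\R^n)}\le C_\epsilon\lambda^{-n/p+\epsilon}\|f\|_{L^p(\R^m)}\qquad\text{for all }\epsilon>0,\ \lambda\ge1.
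\end{equation}
The results are easiest to compare in terms of
\[
p_\sigma(\gamma)=2+\frac{8}{\sigma+2n-2+\gamma}.
\]
A larger $\gamma$ means a wider range. The restriction exponent $\frac{2n}{n-1}$ equals $p_{n-1}(n-1)$.

\begin{theorem}[\cite{St,BG,GHI,HI}]\label{thm universal}
For every phase of signature $\sigma$, the estimate \eqref{eq main} holds for $p\ge p_\sigma(0)$ if $n$ is odd, and for $p\ge p_\sigma(1)$ if $n$ is even. These ranges are sharp in the class of all phases of signature $\sigma$.
\end{theorem}

For generic definite phases and odd $n$, the range obtained in \cite{GLX} corresponds to
\[
0<\gamma<\frac1{2(A(n)+2-n)},
\]
where $A(n)\ge\frac12(n-1)!$ is the minimal contact order defined there. We show that the correct order of magnitude of $\gamma$ is $n$.

\begin{theorem}\label{thm generic}
For every $n\ge3$ there is an open dense set $\mathbf C\subset\mathbf H$ such that each $\phi\in\mathbf C$ has the following properties, for some $\eps_\phi>0$.
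\begin{enumerate}
\item[(a)] If $n\ge7$ and $\phi$ has signature $\sigma$, then \eqref{eq main} holds for $p\ge p_\sigma\bigl(\frac{n-3}{77}\bigr)$.
\item[(b)] If $\phi$ is definite and $a(0)\ne0$, then \eqref{eq main} fails for $2\le p<p_{n-1}(\lfloor n/2\rfloor)$.
\end{enumerate}
\end{theorem}

Part (a) goes beyond Theorem \ref{thm universal} for every signature, in all odd dimensions $n\ge7$ and all even dimensions $n\ge82$. For definite phases, write the critical exponent as $2+c/n$. As $n\to\infty$, the restriction exponent has $c\to2$ and the universal exponent has $c\to\frac83$. A generic definite phase has
\[
\frac{16}7-o(1)\le c\le\frac{77}{29}+o(1),
\]
so it differs from both at leading order. In $\R^3$, part (b) says that $p\ge\frac{22}7$ is necessary for generic definite phases.

Part (a) holds under an explicit condition on a finite jet of $\phi$. Suppose that $\nabla_x\nabla_y\phi(0)$ is invertible. For $(\x_0;y)$ near the origin, the curve through $\x_0=(x_0,t_0)$ with direction $y$ is a graph $t\mapsto(\Phi(t;\x_0,y),t_0+t)$. As in \cite{DGGZ,GLX}, put
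\begin{equation}\label{eq D}
D(t;\x_0,y)=\nabla_y^2\phi(\Phi(t;\x_0,y),t_0+t;y)-\nabla_y^2\phi(\x_0;y),\qquad D(t)=D(t;0,0).
\end{equation}
By $(H_2)$, the matrix $D'(0)$ is invertible and has signature $\sigma$.

\begin{definition}[Minor condition]\label{def minor}
Let $r=\lfloor n/4\rfloor$, and define $\pi_t:\R^m\times\R^m\to\R^m$ by $\pi_t(\omega,\xi)=\omega-D(t)\xi$. The phase $\phi$ satisfies the \emph{minor condition} if $\nabla_x\nabla_y\phi(0)$ is invertible and, for every $m$-dimensional subspace $\Pi\subset\R^{2m}$, some minor of size $m-r$ of $\pi_t|_\Pi$ vanishes to order at most $2m$ at $t=0$.
\end{definition}

\begin{theorem}\label{thm minor}
Let $n\ge7$, and let $\phi\in\mathbf H$ have signature $\sigma$ and satisfy the minor condition. If $\eps_\phi$ is small enough, then \eqref{eq main} holds for $p\ge p_\sigma\bigl(\frac{n-3}{77}\bigr)$.
\end{theorem}

\subsection{History and discussion}

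H\"ormander \cite{Ho} asked whether all phases behave like the phase of the restriction problem. Bourgain \cite{Bo91} showed that they do not. He also showed that in $\R^3$ a generic analytic phase is strictly better than the worst case, and strictly worse than the restriction conjecture would suggest. Improvements over the universal range under contact order or non-compression hypotheses were later obtained in \cite{DGGZ,CGGHIW,GLX,BHLRX}. These concern odd dimensions, and the obstacle in even dimensions is explained in \cite[Section 2]{GLX}. In the negative direction, Guo, Wang and Zhang \cite{GWZ} proved that the restriction range fails whenever Bourgain's condition fails. For definite phases, their necessary condition reads $\gamma\le n-1-O(1/n)$.

On the Kakeya side, Nadjimzadah \cite{Na} found a way to lift polynomial curves to lines in a higher dimension. Assuming the linear Kakeya conjecture, he obtained full Hausdorff dimension for a dense subset of the curve families introduced in \cite{GGNSZ}, and he suggested that this should hold on an open dense set. Those families need not come from a phase. Theorem \ref{thm Kakeya} combines his lifting with a category argument and with the approximation of symplectic maps by shears, a technique from \cite{AL,Tu}.

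The proof of Theorem \ref{thm minor} follows the strategy of Wang and Wu \cite{WW}, which combines refined decoupling with a two-ends incidence estimate. The new ingredient is the incidence estimate, Theorem \ref{thm ends}. If Bourgain's bush argument \cite{Bo91b} is nearly sharp, then a few bushes cover much of the union of the tubes. By the endpoint multilinear Kakeya inequality, used as in Guth's planiness estimate \cite{Gu}, each of these bushes lies in a semialgebraic set that is not much larger than the bush. Many curves then pass through the same two such sets, and a Jacobian argument in the style of Katz and Rogers \cite{KR} shows that these curves must spread out. The contact order condition of \cite{GLX} controls full determinants. We give up a quarter of the directions, and in exchange we need only $2m$ derivatives.

We do not prove Theorem \ref{thm Kakeya} for Hausdorff dimension or on an open dense set: its proof controls only a sparse sequence of scales. We also do not find the sharp generic value of $\gamma$, and we obtain no improvement of \eqref{eq main} in even dimensions below $82$.

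\subsection{Structure of the paper}

Section \ref{sec reduction} reduces Theorem \ref{thm minor} to a local estimate, and Section \ref{sec decoupling} proves the refined decoupling inequality that we need. Section \ref{sec minor} turns the minor condition into a lower bound for Jacobians. Section \ref{sec ends} proves the two-ends estimate, and Section \ref{sec proof} completes the proof of Theorem \ref{thm minor}. Section \ref{sec example} contains the counterexample. Theorems \ref{thm generic} and \ref{thm Kakeya} are proved in Sections \ref{sec generic} and \ref{sec packing}.

\subsection*{Notation}

We write $A\lesssim B$ if $A\le CB$, and $A\sim B$ if $A\lesssim B\lesssim A$. Constants may depend on $n$, $\phi$, $a$ and on the small exponents fixed in an argument, but never on a scale. The constant in an exponent $O(\beta)$ depends only on $n$. The $\delta$-neighborhood of $E$ is $\mathcal N_\delta(E)$, and $\mathbb B$ is the closed unit ball of $\R^m$. For a matrix $A$, the number $|{\wedge}^lA|$ is the product of its $l$ largest singular values. It is comparable to the largest minor of size $l$.

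\section{Standard reductions}\label{sec reduction}

Until the end of Section \ref{sec proof}, $\phi$ is as in Theorem \ref{thm minor} and $\eps_\phi$ is sufficiently small. Put $\nu=(m-\sigma)/2$ and
\begin{gather*}
G=\frac{3m+1}7,\qquad U=\frac{5m+G}{11}=\frac{38m+1}{77},\qquad b=\frac{2m+4}{11},\\
\frac1q=m-\frac{\nu+U}2,\qquad\frac1{q_0}=\frac{m-\nu}2,\qquad p=2+2q,\qquad p_0=2+2q_0.
\end{gather*}
Since $m-2U=\frac{n-3}{77}$, we have $p=p_\sigma(\frac{n-3}{77})$. Since $m\ge6$,
\begin{equation}\label{eq numerology}
\frac1q-\frac1{q_0}=\frac{39m-1}{154}\ge b.
\end{equation}
Let $\mathcal T^\lambda f(\x)=T_\lambda f(\x/\lambda)$. Let $\|f\|_{*,R}^2$ be the supremum of the averages of $|f|^2$ over balls of radius $R^{-1/2}$.

\begin{prop}\label{prop local}
Let $0<\beta<\frac1{10}$. For $R\ge1$, $\lambda\ge R^{1+\beta}$ and every ball $B_R$ of radius $R$,
\[
\|\mathcal T^\lambda f\|_{L^p(B_R)}^p\lesssim R^{O(\beta)}\|f\|_2^2\|f\|_{*,R}^{p-2}.
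\]
\end{prop}

This implies Theorem \ref{thm minor}. Take $R=\lambda^{1/(1+\beta)}$ and sum over $\lambda^{O(\beta)}$ balls to get $\|\mathcal T^\lambda f\|_p^p\lesssim\lambda^{O(\beta)}\|f\|_2^2\|f\|_\infty^{p-2}$. A function on the unit ball with $\|f\|_p=1$ splits into $O(\log\lambda)$ pieces on each of which $|f|$ is constant up to a factor $2$, and a remainder with $L^1$ norm $O(\lambda^{-n})$. Since $\beta$ is arbitrary, \eqref{eq main} follows at the exponent $p$. Larger exponents follow by interpolation with $L^\infty$.

\subsection{Wave packet decomposition}

Fix $\beta$, a large $R$, and a ball $B_R$ with center $\lambda\x_0$ that meets the rescaled support of $a$. Translate its center to the origin. After multiplying $f$ by a unimodular function, we may take the phase of $\mathcal T^\lambda$ to be
\[
\psi(\x;y)=\lambda\phi(\x_0+\x/\lambda;y)-\lambda\phi(\x_0;y).
\]
All its $y$-derivatives are $O(R)$ when $|\x|\lesssim R$.

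Let $J=\lceil2/\beta\rceil$ and $K=\lceil R^{1/(2J)}\rceil$, so that $K^J\sim R^{1/2}$ and $K\lesssim R^{\beta/4}$. Tile $\R^m$ by grid cubes $\theta$ of side $K^{-J}$, with centers $y_\theta$. Expand $f1_\theta$ in a Fourier series on $2\theta$, and multiply by a bump function $\chi_\theta$ that equals $1$ on $\theta$ and is supported in $2\theta$. This gives
\[
f=\sum_Tf_T,\qquad f_T=c_Te^{-iv\cdot y}\chi_\theta,\qquad T=(\theta,v),\quad v\in\pi K^J\mathbb Z^m.
\]
We write $F_T=\mathcal T^\lambda f_T$, and identify $T$ with the tube
\[
\{\x:|\nabla_y\psi(\x;y_\theta)-v|\le R^{1/2+\beta}\}.
\]
Integration by parts shows that, for $|\x|\lesssim R$ and every $N$,
\begin{equation}\label{eq decay}
|F_T(\x)|\lesssim_NR^{-m/4}\|f_T\|_2\bigl(1+R^{-1/2}|\nabla_y\psi(\x;y_\theta)-v|\bigr)^{-N}.
\end{equation}
We call a term \emph{negligible} if it is $O_N(R^{-N})$ for all $N$ when $\|f\|_2=1$.

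By Plancherel's theorem, $\sum_v\|f_{(\theta,v)}\|_2^2\sim\|f\|_{L^2(\theta)}^2$. Moreover, every partial sum $f'=\sum_{T\in\T}f_T$ satisfies
\begin{equation}\label{eq orth}
\|f'\|_2^2\lesssim\sum_{T\in\T}\|f_T\|_2^2,\qquad\|f'\|_{*,R'}\lesssim\|f\|_{*,R}\quad(1\le R'\le R).
\end{equation}
We also use H\"ormander's $L^2$ estimate \cite{Ho}: for each $t$,
\begin{equation}\label{eq L2}
\|\mathcal T^\lambda f(\cdot,t)\|_{L^2(\R^m)}\lesssim\|f\|_2.
\end{equation}

\section{Refined decoupling}\label{sec decoupling}

Refined decoupling for the paraboloid appears in \cite{GIOW}. Decoupling with variable coefficients is due to \cite{BHS}, and a refined version for definite phases is in \cite{ILX}. We need arbitrary signature, so we include a proof along the same lines. It rests on the following theorem.

\begin{theorem}[Bourgain--Demeter \cite{BD15,BD17}]\label{thm BD}
Let $M$ be a symmetric $m\times m$ matrix of signature $\sigma$ with $\|M\|+\|M^{-1}\|\lesssim1$. Let $\tau$ run over boundedly overlapping cubes of side $\sim K^{-1}$ in a bounded set. Suppose that $\widehat{G_\tau}$ is supported in the $O(K^{-2})$-neighborhood of the graph of $\frac12\langle M\xi,\xi\rangle$ over $\tau$. Then for every $\epsilon>0$,
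\[
\Bigl\|\sum_\tau G_\tau\Bigr\|_{p_0}^{p_0}\lesssim_\epsilon K^{\nu q_0+\epsilon}\Bigl(\sum_\tau\|G_\tau\|_{p_0}^2\Bigr)^{p_0/2}.
\]
\end{theorem}

\begin{prop}\label{prop refined}
Let $\T$ be a set of tubes with $\|f_T\|_2\lesssim\alpha$ for all $T\in\T$. Suppose that each point of $S\subset B_{2R}$ lies in at most $\mu$ tubes of $\T$, where $\mu\ge1$. Then, up to a negligible term,
\[
\int_S\Bigl|\sum_{T\in\T}F_T\Bigr|^{p_0}\lesssim R^{1+O(\beta)}\bigl(\mu\alpha^2R^{(\nu-m)/2}\bigr)^{q_0}\sum_{T\in\T}\|f_T\|_2^2.
\]
\end{prop}

\begin{proof}
We omit negligible terms. For $2\le j\le J$ let $r_j=(1-\frac j{2J})R^{1/2+\beta}$. For a grid cube $\tau$ of side $K^{-j}$, let $\T_\tau$ be the set of $(\theta,v)\in\T$ with $\theta\subset\tau$, and let $F_\tau=\sum_{T\in\T_\tau}F_T$. Define
\[
w_\tau(\x)=\max\bigl(1,\#\{(\theta,v)\in\T_\tau:|\nabla_y\psi(\x;y_\theta)-v|\le r_j\}\bigr)
\]
and, with a large constant $C$,
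\[
I_j=\sum_\tau\int_{B_{C^jR}}|F_\tau|^{p_0}w_\tau^{-q_0}.
\]
Since $w_\tau\le\mu$ on $S$, H\"older's inequality bounds the integral in the statement by $R^{O(\beta)}\mu^{q_0}I_2$. For fixed $\theta$ the tubes overlap $R^{O(\beta)}$ times, so \eqref{eq decay} and \eqref{eq L2} give
\[
I_J\lesssim R^{1+O(\beta)}(R^{-m/2}\alpha^2)^{q_0}\sum_{T\in\T}\|f_T\|_2^2.
\]
It therefore suffices to prove that $I_j\lesssim K^{\nu q_0+O(\beta)}I_{j+1}$ for $2\le j<J$.

Fix $\tau$ of side $h=K^{-j}$, with center $y_\tau$ and children $\tau'$. Use the coordinates
\[
u=h\nabla_y\psi(\x;y_\tau),\qquad s=h^2t,
\]
whose Jacobian is comparable to a constant. Let $B$ be a grid cube of side $K^2$ in these coordinates that meets $B_{C^jR}$. In the variable $\x$ its diameter is $O(K^2h^{-2})=O(R)$, so $2B\subset B_{C^{j+1}R}$. By Taylor's formula, for $|\xi|\lesssim1$,
\[
\Psi(u,s;\xi):=\psi(\x;y_\tau+h\xi)-\psi(\x;y_\tau)=u\cdot\xi+\lambda h^2E\Bigl(\frac u{\lambda h},\frac s{\lambda h^2};\xi\Bigr).
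\]
Here $E$ has uniformly bounded derivatives. Its derivative in the second variable, at the origin, is $\frac12\langle M\xi,\xi\rangle+O(h)$ with $M=D'(0;\x_0,y_\tau)$. Since $h\le K^{-2}$ and $R/\lambda\lesssim K^{-2}$, on $2B$ we have
\[
\nabla_{u,s}\Psi=\bigl(\xi,\tfrac12\langle M\xi,\xi\rangle\bigr)+O(K^{-2}),\qquad\nabla_{u,s}^k\Psi=O(K^{-2k})\quad(k\ge2).
\]
Let $\chi_B$ be a bump function equal to $1$ on $B$ and supported in $2B$. Up to a negligible term, the Fourier transform of $\chi_Be^{-i\psi(\x;y_\tau)}F_{\tau'}$ in $(u,s)$ is then supported in the $K^{-2+2\beta}$-neighborhood of the cap corresponding to $2\tau'$. Group the $\tau'$ into cubes of relative side $\sim K^{-1+\beta}$. Theorem \ref{thm BD} for the groups, and the triangle inequality within each group, give
\begin{equation}\label{eq onestep}
\int_B|F_\tau|^{p_0}\lesssim K^{\nu q_0+O(\beta)}\Bigl(\sum_{\tau'}\|F_{\tau'}\|_{L^{p_0}(2B)}^2\Bigr)^{p_0/2}.
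\end{equation}

Let $n_{\tau'}$ be the number of $(\theta,v)\in\T_{\tau'}$ such that $|\nabla_y\psi(\cdot;y_\theta)-v|\le r_{j+1}$ somewhere on $2B$. Terms of \eqref{eq onestep} with $n_{\tau'}=0$ are negligible, and for the others $w_{\tau'}\le n_{\tau'}$ on $2B$. For $\theta\subset\tau$, the function $\nabla_y\psi(\cdot;y_\theta)$ varies on $2B$ by $O(K^2/h)=O(KR^{1/2})$, which is less than $r_j-r_{j+1}$. Hence $\sum_{\tau'}n_{\tau'}\le w_\tau$ on $B$. By H\"older's inequality,
\[
\Bigl(\sum_{n_{\tau'}\ge1}\|F_{\tau'}\|_{L^{p_0}(2B)}^2\Bigr)^{p_0/2}\le\Bigl(\sum_{\tau'}n_{\tau'}\Bigr)^{q_0}\sum_{n_{\tau'}\ge1}n_{\tau'}^{-q_0}\int_{2B}|F_{\tau'}|^{p_0}.
\]
It follows that
\[
\int_B|F_\tau|^{p_0}w_\tau^{-q_0}\lesssim K^{\nu q_0+O(\beta)}\sum_{\tau'}\int_{2B}|F_{\tau'}|^{p_0}w_{\tau'}^{-q_0}.
\]
Summing over $B$ and $\tau$ finishes the proof.
\end{proof}

\section{The minor condition and a lower bound for Jacobians}\label{sec minor}

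Fix $\x_0$ with $|x_0|,|t_0|\le2\eps_\phi$, a constant $C_0$, and a small $\rho>0$. We magnify the $\rho$-neighborhood of $\x_0$ to unit size. The Kakeya curves become the graphs over $|s|\le1$ of
\begin{equation}\label{eq curves}
X_z(s)=\rho^{-1}\bigl(\Phi(\rho s;(x_0+\rho w,t_0),y)-x_0\bigr)=w+s\,g(\rho w,\rho s,y).
\end{equation}
Here $z=(w,y)$ with $|w|\le2C_0$ and $|y|\le3\eps_\phi$, and $g$ is smooth with bounds independent of $\rho$ and $\x_0$. Differentiating the identity
\[
\nabla_y\phi(x_0+\rho X_z(s),t_0+\rho s;y)=\nabla_y\phi(x_0+\rho w,t_0;y)
\]
in $z$ gives
\begin{equation}\label{eq Jacobi}
\nabla_zX_z(s)(\dot w,\dot y)=N_s^{-1}\bigl(N_0\dot w-\rho^{-1}D_z(\rho s)\dot y\bigr).
\end{equation}
In this formula $N_s$ is the mixed Hessian $\nabla_x\nabla_y\phi$ along the curve, and $D_z(t)=D(t;(x_0+\rho w,t_0),y)$.

The next bound is uniform in $\rho$. For small $\rho$ it holds because the curves are almost straight, and for larger $\rho$ it comes from the minor condition.

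\begin{prop}\label{prop Jacobian}
Let $L$ be a $2m\times2m$ matrix with singular values in $[\delta,1]$. Let $L_w$ and $L_y$ consist of its first and last $m$ rows. Then
\[
\sup_{|s|\le1}\bigl|{\wedge}^m\bigl(\nabla_zX_z(s)L\bigr)\bigr|\gtrsim\delta^G|{\wedge}^mL_y|.
\]
\end{prop}

\begin{proof}
By \eqref{eq Jacobi} we may replace $\nabla_zX_z(s)L$ by
\[
M_s=N_0L_w-\rho^{-1}D_z(\rho s)L_y.
\]
All $m$ singular values of $M_s$ are $\gtrsim\delta$.

Let $s_0=c\min(1,(\delta/\rho)^{1/2})$ with $c$ small. For $|s|\le s_0$, the matrices $M_s$ and $M_0-sD_z'(0)L_y$ differ by $O(c^2\delta)$, so they have comparable singular values. The minors of size $m$ of the second matrix are polynomials in $s$ of degree at most $m$. In one of them the coefficient of $s^m$ has size $\sim|{\wedge}^mL_y|$. Hence
\begin{equation}\label{eq J1}
\sup_{|s|\le1}|{\wedge}^mM_s|\gtrsim\min(1,\delta/\rho)^{m/2}|{\wedge}^mL_y|.
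\end{equation}

Next let $\pi_t^z(\omega,\xi)=\omega-D_z(t)\xi$, and let $\Pi$ be an $m$-dimensional subspace, with an orthonormal basis. By the minor condition and the compactness of the Grassmannian, some derivative of order at most $2m$ of some minor of size $m-r$ of $\pi_t|_\Pi$ has size $\gtrsim1$ at $t=0$, uniformly in $\Pi$. If $\eps_\phi$ and $\rho$ are small, the same is true of $\pi_t^z$. Taylor's formula then gives
\begin{equation}\label{eq order}
\sup_{|t|\le\rho}\bigl|{\wedge}^{m-r}(\pi^z_t|_\Pi)\bigr|\gtrsim\rho^{2m}.
\end{equation}
Let $e$ be the restriction of $(\rho N_0L_w,L_y)$ to the $m$-dimensional space $(\ker L_y)^\perp$, and let $\Pi$ be its image. The singular values of $e$ are $O(1)$ and their product is at least $|{\wedge}^mL_y|$. So the product of any $m-r$ of them is $\gtrsim|{\wedge}^mL_y|$. On $(\ker L_y)^\perp$ we have $\rho M_s=\pi^z_{\rho s}\circ e$. Therefore \eqref{eq order} yields
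\begin{equation}\label{eq J2}
\sup_{|s|\le1}|{\wedge}^mM_s|\gtrsim\delta^r\sup_{|s|\le1}|{\wedge}^{m-r}M_s|\gtrsim\delta^r\rho^{m+r}|{\wedge}^mL_y|.
\end{equation}

Put $c_*=\frac{m-2}{7m}$. If $\rho\le\delta^{c_*}$, use \eqref{eq J1} and $\frac m2(1-c_*)=G$. Otherwise use \eqref{eq J2} and
\[
r+c_*(m+r)\le\frac{m+1}4+\frac{(m-2)(5m+1)}{28m}\le\frac{3m}7\le G.\qedhere
\]
\end{proof}

\section{A two-ends estimate for curved tubes}\label{sec ends}

\subsection{Definitions and tools}

Let $1/\delta$ be an integer, and tile $\R^m\times[-1,1]$ by cubes $Q$ of side $\delta$, with centers $(x_Q,s_Q)$. A \emph{slab} of height $h$ is a set $\R^m\times I$, where $I$ is an interval of length $h$.

\begin{definition}[Two-ends shading]
A \emph{shading} of $z$ is a set $Y(z)$ of cubes that lie within distance $O(\delta)$ of the graph of $X_z$. It is \emph{$(\eta,\eta')$-two-ends} if each slab of height $\delta^\eta$ meets at most $\delta^{\eta'}\#Y(z)$ of its cubes.
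\end{definition}

\begin{theorem}\label{thm ends}
For every $0<\beta<\frac1{10}$ there is $\eta_0>0$ such that the following holds for $0<\eta\le\eta_0$, $\eta'>0$, all sufficiently small $\delta$, and $0<\rho\le\delta^\beta$. Let $Z$ be a set of parameters $(w,y)$, with $|w|\le C_0$ and $|y|\le2\eps_\phi$, whose directions $y$ are $\delta$-separated. Suppose that each $z\in Z$ has an $(\eta,\eta')$-two-ends shading with $\#Y(z)\sim\kappa/\delta$. Then
\[
\sum_{z\in Z}\#Y(z)\lesssim\delta^{-U-\beta}\kappa^{-b}\,\#\bigcup_{z\in Z}Y(z).
\]
\end{theorem}

We use the endpoint multilinear Kakeya inequality for algebraic curves. The following is the case of curves in Zhang's multilinear variety theorem, which extends \cite{Gu} and \cite{BG}.

\begin{theorem}[Zhang \cite{Zh}]\label{thm Zhang}
Let $\Gamma\subset\R^n$ be part of a possibly reducible algebraic curve of degree $A$, with unit tangent $\mathbf t$ and arc length measure $dl$. Then
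\[
\int_{\R^n}\Bigl(\int_{(\Gamma\cap B(\x,1))^n}|\mathbf t(\x_1)\wedge\dots\wedge\mathbf t(\x_n)|\,dl(\x_1)\cdots dl(\x_n)\Bigr)^{\frac1{n-1}}d\x\lesssim_nA^{\frac n{n-1}}.
\]
\end{theorem}

We also use two standard facts about semialgebraic sets and maps of bounded complexity; see \cite{vdD,YC}. First, such a subset of a fixed ball has bounded $m$-dimensional Hausdorff measure if its dimension is at most $m$. Second, such a map has a section of bounded complexity over its image.

\begin{lemma}\label{lem tame}
Let $O\subset\mathbb B\times\mathbb B$ be open, and let $F:O\to\R^m$ be a smooth submersion that is semialgebraic of bounded complexity. Put $J_F=|{\wedge}^m\nabla F|$. Then, for measurable $A\subset\R^m$ and $h>0$,
\[
\int_{F^{-1}(A)}J_F\lesssim|A|,\qquad|F(\{J_F\le h\})|\lesssim h.
\]
\end{lemma}

\begin{proof}
The first bound follows from the coarea formula, since the fibers have bounded measure. For the second, choose $\Sigma\subset\{J_F\le h\}$ of bounded complexity that $F$ maps bijectively onto $F(\{J_F\le h\})$. Then $\dim\Sigma\le m$, and the area formula gives $|F(\Sigma)|\le h\mathcal H^m(\Sigma)\lesssim h$.
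\end{proof}

\subsection{Proof of Theorem \ref{thm ends}}

In this proof $A\lessapprox B$ means $A\lesssim\delta^{-C\eta}B$, where $C$ depends only on $n$ and $\beta$.

\medskip\noindent\emph{Step 1: reductions.}
Let $\beta'=\beta/(2m)$. At the cost of a factor $\delta^{-\beta/2}$, we may assume that all directions lie in a ball $B(y_0,\delta^{\beta'})$. Let
\[
\mathcal D=\{(w,y):|w|<2C_0,\ |y-y_0|<2\delta^{\beta'}\}.
\]
Replace $g$ in \eqref{eq curves} by its Taylor polynomial at $(0,0,y_0)$ of degree $\lceil10/\beta'\rceil$. On $\mathcal D\times[-1,1]$ this changes $X$ and its derivatives of order at most two by $O(\delta^3)$. The sets $Y(z)$ are still shadings. Proposition \ref{prop Jacobian} still holds for matrices $L$ with singular values at least $\delta^2$, because the singular values of $\nabla_zX_z(s)L$ change by bounded factors. From now on $X$ is a polynomial in $(z,s)$ of bounded degree.

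By \eqref{eq Jacobi}, for all $s,s'\in[-1,1]$ the derivative of the map
\begin{equation}\label{eq twopoint}
z\longmapsto\Bigl(X_z(s),\frac{X_z(s')-X_z(s)}{s'-s}\Bigr)
\end{equation}
is close to an invertible matrix that does not depend on $z$. For $s'=s$ the second entry means $X_z'(s)$. Since $\mathcal D$ is convex, these maps are uniformly bi-Lipschitz. We call two times, or two cubes, \emph{separated} if the times differ by at least $\delta^\eta/4$. Two separated cubes belong to the shadings of $\lessapprox1$ common elements of $Z$.

Put $N=\#Z$ and $\ell=\kappa/\delta$. Choose a dyadic $\mu$ such that the set $E$ of cubes lying in between $\mu$ and $2\mu$ shadings satisfies
\begin{equation}\label{eq E}
\frac{N\ell}{\log(1/\delta)}\lesssim\mu\,\#E\lesssim N\ell.
\end{equation}
We will prove that
\begin{equation}\label{eq goal}
\mu^{11}\lessapprox\delta^{-G}\kappa^{-2m-4}N^5.
\end{equation}
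Since $N\lesssim\delta^{-m}$, this gives $\mu\lessapprox\delta^{-U}\kappa^{-b}$. The theorem then follows from \eqref{eq E} if $\eta_0$ is small.

Let $E'\subset E$ with $\#E'\ge\frac12\#E$. Call $z$ \emph{rich for $E'$} if $\#(Y(z)\cap E')\ge c\ell/\log(1/\delta)$. For small $c$, the rich elements account for at least half of the incidences with $E'$. Thus there are $\gtrapprox N$ rich elements, and $\gtrsim\#E$ cubes lie in the shadings of $\gtrsim\mu$ rich elements. By the two-ends condition, if $z$ is rich, then any $O(1)$ slabs of height $\delta^\eta$ meet at most half of $Y(z)\cap E'$.

\medskip\noindent\emph{Step 2: a bush whose velocities lie in a small ellipsoid.}
Given $v_0,\dots,v_m\in\R^m$, let $V$ be the matrix with columns $v_i-v_0$, and put
\[
\Delta(v_0,\dots,v_m)=\det(VV^T+\delta^2I)^{1/2}.
\]
Moving each $v_i$ by $O(\delta)$ changes $\Delta$ by a bounded factor. Let $e_0=0$, and let $e_1,\dots,e_m$ be the standard basis. By multilinearity, $\delta^{m-l}$ times any minor of $V$ of size $l$ is a bounded linear combination of the numbers $\det(v_i-v_0+\delta e_{k_i})_{i=1}^m$. Hence
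\[
\Delta(v_0,\dots,v_m)\lesssim\sum_{0\le k_1,\dots,k_m\le m}\bigl|\det(v_i-v_0+\delta e_{k_i})_{i=1}^m\bigr|.
\]
Apply Theorem \ref{thm Zhang}, at a scale that is a large multiple of $\delta$, to the union of the graphs of $X_z(s)+\delta se_k$ for $z\in Z$ and $0\le k\le m$. This union has degree $O(N)$. Writing $Z(Q)=\{z:Q\in Y(z)\}$, we get
\begin{equation}\label{eq multi}
\sum_Q\Bigl(\sum_{z_0,\dots,z_m\in Z(Q)}\Delta\bigl(X_{z_0}'(s_Q),\dots,X_{z_m}'(s_Q)\bigr)\Bigr)^{1/m}\lesssim N^{n/m}.
\end{equation}

Let $E'$ be as in Step 1, and let $Z'(Q)$ be the set of elements of $Z(Q)$ that are rich for $E'$. By \eqref{eq multi} and \eqref{eq E}, there is a cube $Q$ with $\#Z'(Q)\sim\mu$ such that the average of $\Delta$ over $Z'(Q)^{m+1}$ is
\[
\lesssim(N/\mu)^n(\#E)^{-m}\lessapprox\Delta_0:=\frac N\mu\,\delta^m\kappa^{-m}.
\]
Choose $z_0,\dots,z_{m+1}$ independently and uniformly from $Z'(Q)$, and let $v_i=X_{z_i}'(s_Q)$. Any $m+2$ points of $\R^m$ are affinely dependent. So one of them is an affine combination of the others with coefficients in $[-1,1]$. By symmetry, $v_{m+1}\in v_0+V[-1,1]^m$ with probability at least $1/(m+2)$. By Markov's inequality, we can therefore fix $z_0,\dots,z_m$ such that $\Delta(v_0,\dots,v_m)\lessapprox\Delta_0$ and
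\begin{equation}\label{eq ellipsoid}
X_z'(s_Q)\in v_0+\Lambda\mathbb B,\qquad\text{where }\Lambda=\sqrt m\,(VV^T+\delta^2I)^{1/2},
\end{equation}
for $\gtrsim\mu$ elements $z\in Z'(Q)$. We call this set of elements, together with $Q$, $v_0$ and $\Lambda$, a \emph{bush}. We have $\det\Lambda\lessapprox\Delta_0$, and the singular values of $\Lambda$ lie between $\delta$ and $O(1)$.

The bush \emph{captures} a cube if that cube is separated from $Q$ and lies in the shading of one of its elements. By richness and Step 1, it captures $\gtrapprox\mu\ell$ cubes of $E'$.

\medskip\noindent\emph{Step 3: many curves pass through two bushes.}
Start with $E'=E$, remove the cubes captured in Step 2, and repeat until less than half of $E$ remains. This produces $\lessapprox\#E/(\mu\ell)\lesssim N/\mu^2$ bushes, which together capture a set $E''\subset E$ with $\#E''\ge\frac12\#E$.

There are $\gtrapprox N$ elements $z$ that are rich for $E''$. Each of them has $\gtrapprox\ell^2$ separated pairs of cubes in $Y(z)\cap E''$, and $O(1)$ cubes at any one time. We pigeonhole the two times and the two capturing bushes. This gives separated times $s_1,s_2$, two bushes with data $(Q_i,v_{0,i},\Lambda_i)$, and a set $Z_1\subset Z$ with
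\begin{equation}\label{eq N1}
N_1:=\#Z_1\gtrapprox N\ell^2\delta^2\Bigl(\frac{\mu^2}N\Bigr)^2=\frac{\kappa^2\mu^4}N.
\end{equation}
Every $z\in Z_1$ is rich for $E''$, and for $i=1,2$ its shading contains a cube at time $s_i$ that is captured by the $i$th bush.

We now parametrize a small set containing $Z_1$. Let $\mathcal V_i(x)$ be the velocity at time $s_{Q_i}$ of the curve with parameter in $\mathcal D$ that joins $(x_{Q_i},s_{Q_i})$ to $(x,s_i)$, whenever this curve exists. By \eqref{eq twopoint}, $\mathcal V_i$ is a semialgebraic diffeomorphism between open sets, and $\nabla\mathcal V_i$ and its inverse are $O(\delta^{-\eta})$. Suppose that $x$ is within $O(\delta)$ of a cube at time $s_i$ captured by the $i$th bush. Then the joining curve exists, and its parameter is within $O(\delta^{1-\eta})$ of an element of that bush. By \eqref{eq ellipsoid}, $\mathcal V_i(x)$ lies in the interior of $v_{0,i}+C\delta^{-\eta}\Lambda_i\mathbb B$ for a large constant $C$.

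For $z=(w,y)\in Z_1$ let $B_z=B(w,\delta/2)\times B(y,\delta/2)$. We have shown that the injective map
\[
z'\longmapsto\Bigl(C^{-1}\delta^\eta\Lambda_i^{-1}\bigl(\mathcal V_i(X_{z'}(s_i))-v_{0,i}\bigr)\Bigr)_{i=1,2}
\]
sends every $B_z$ into the interior of $\mathbb B\times\mathbb B$. Let $O$ be the part of its image in that interior, and let $\Theta:O\to\mathcal D$ be the inverse map. Then $\Theta$ is a diffeomorphism onto its image and is semialgebraic of bounded complexity. The singular values of $\nabla\Theta$ are $\gtrapprox\delta$ and $\lessapprox1$, and
\begin{equation}\label{eq Theta}
\bigcup_{z\in Z_1}B_z\subset\Theta(O),\qquad|\det\nabla\Theta|\lessapprox\Delta_0^2.
\end{equation}

\medskip\noindent\emph{Step 4: these curves spread out.}
For $\zeta\in O$, let $y(\zeta)$ be the direction component of $\Theta(\zeta)$, and put
\[
J_*(\zeta)=|{\wedge}^m\nabla y(\zeta)|,\qquad J_s(\zeta)=\bigl|{\wedge}^m\nabla_\zeta X_{\Theta(\zeta)}(s)\bigr|.
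\]
Let $h=cN_1\delta^m$ with $c$ small. The direction balls $B(y,\delta/2)$ of the elements of $Z_1$ are disjoint. By Lemma \ref{lem tame}, $y(\{J_*\le h\})$ covers at most half of their union. Let $\Omega$ be the set of $\zeta\in O$ such that $J_*(\zeta)>h$ and $\Theta(\zeta)\in B_z$ for some $z\in Z_1$. Then $|\Theta(\Omega)|\gtrsim N_1\delta^{2m}$, and \eqref{eq Theta} gives
\[
|\Omega|\gtrapprox N_1\delta^{2m}\Delta_0^{-2}.
\]

Fix $\zeta\in\Omega$, with $\Theta(\zeta)\in B_z$. Apply Proposition \ref{prop Jacobian} to $L=\nabla\Theta(\zeta)/\|\nabla\Theta(\zeta)\|$, with $\delta^{1+C\eta}$ in place of $\delta$. It gives $\sup_{|s|\le1}J_s(\zeta)\gtrapprox\delta^Gh$. The function $J_s(\zeta)^2$ is a polynomial in $s$ of bounded degree. Factoring it, we see that $J_s(\zeta)\gtrapprox\delta^Gh$ outside the $O(1)$ intervals of length $\delta^\eta$ centered at the real parts of its roots. Since $z$ is rich, there is a set of $s$ of measure $\gtrapprox\kappa$ on which this lower bound holds and $(X_{\Theta(\zeta)}(s),s)$ lies within $O(\delta)$ of a cube of $E$.

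Apply the first part of Lemma \ref{lem tame} for each $s$, and integrate in $s$. We obtain
\[
\delta^n\#E\gtrapprox\kappa\,|\Omega|\,\delta^Gh\gtrapprox\kappa\,\delta^{G+3m}N_1^2\Delta_0^{-2}.
\]
By \eqref{eq E}, the left side is $O(\kappa\delta^mN/\mu)$. Inserting the value of $\Delta_0$, we find
\[
N_1^2\lessapprox\delta^{-G}\kappa^{-2m}(N/\mu)^3.
\]
Together with \eqref{eq N1}, this proves \eqref{eq goal}.\qed

\section{Proof of Proposition \ref{prop local} via the two-ends estimate}\label{sec proof}

Let $\mathcal A(R)$ be the smallest constant such that
\[
\|\mathcal T^\lambda f\|_{L^p(B_R)}^p\le\mathcal A(R)\|f\|_2^2\|f\|_{*,R}^{p-2}
\]
for all $\lambda\ge R^{1+\beta}$, all $B_R$ and all $f$. Trivially $\mathcal A(R)\lesssim R^n$. Let $\eta=\min(\eta_0/3,\beta/2)$. We claim that, for large $R$,
\begin{equation}\label{eq recursion}
\mathcal A(R)\lesssim(\log R)^{O(1)}R^{\eta^2}\mathcal A(R^{1-\eta})+R^{C_1\beta},
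\end{equation}
where $C_1$ depends only on $n$. Since $\eta^2<\eta\beta$, induction on $R$ then gives $\mathcal A(R)\lesssim R^{(C_1+1)\beta}$, which is the proposition.

Normalize $\|f\|_2=1$, with $f$ supported in $\{|y|\le\eps_\phi\}$. Then $\|f\|_{*,R}\gtrsim1$. Discard the tubes that miss $B_{2R}$ and those with $\|f_T\|_2\le R^{-100n}$, and let $F$ be the sum of the remaining $F_T$. Choose $\delta\sim R^{-1/2+\beta}$ with $1/\delta$ an integer. Cover $B_R$ by grid cubes of side $\delta R$, and group their layers into $O(R^\eta)$ slabs $S_k$ of height $\sim R^{1-\eta}$.

We may assume that $\|F\|_{L^p(B_R)}\ge1$. By dyadic pigeonholing there are $H\ge R^{-n}$ and a set $\mathcal X$ of cubes such that
\[
\|F\|_{L^p(Q)}\sim H\quad(Q\in\mathcal X),\qquad\|F\|_{L^p(B_R)}^p\lesssim(\log R)H^p\#\mathcal X.
\]
Let $Y_k(T)$ be the set of cubes of $\mathcal X$ in $S_k$ that meet $T$. For dyadic numbers $\alpha,h,L$, let $\T$ be the set of tubes with $\|f_T\|_2\in[\alpha,2\alpha)$ for which the number of $k$ with $\#Y_k(T)\in[h,2h)$ lies in $[L,2L)$. Put
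\[
\T_k=\{T\in\T:\#Y_k(T)\in[h,2h)\},\qquad F_k=\sum_{T\in\T_k}F_T.
\]
A tube that meets a cube of $\mathcal X$ in $S_k$ belongs to $\T_k$ for exactly one triple $(\alpha,h,L)$. So we can fix a triple, and a set $\mathcal X'\subset\mathcal X$ with $\#\mathcal X'\gtrsim(\log R)^{-3}\#\mathcal X$, such that
\[
\|F_k\|_{L^p(Q)}\gtrsim(\log R)^{-3}H\qquad\text{whenever }Q\in\mathcal X'\text{ and }Q\subset S_k.
\]
If $S$ is the union of at least half of the cubes of $\mathcal X'$, then
\begin{equation}\label{eq pigeon}
\|F\|_{L^p(B_R)}^p\lesssim(\log R)^{O(1)}\sum_k\int_{S\cap S_k}|F_k|^p.
\end{equation}

\medskip\noindent\emph{The case $L\le R^{\eta^2}$.}
Cover each $S_k\cap B_{2R}$ by boundedly overlapping balls $B'$ of radius $R^{1-\eta}$. Let $f_{k,B'}$ be the sum of $f_T$ over the tubes $T\in\T_k$ that meet $B'$. On $B'$ we have $F_k=\mathcal T^\lambda f_{k,B'}$, up to a negligible term. Each tube is used for $O(L)$ pairs $(k,B')$. By \eqref{eq orth}, the sum in \eqref{eq pigeon} is $\lesssim(L\mathcal A(R^{1-\eta})+1)\|f\|_{*,R}^{p-2}$, as required for \eqref{eq recursion}.

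\medskip\noindent\emph{The case $L>R^{\eta^2}$.}
For $T\in\T$ let $Y(T)$ be the union of the $Y_k(T)$ over those $k$ with $T\in\T_k$. Then $\#Y(T)\sim\kappa/\delta$, where $\kappa=\delta hL\lesssim1$. After dilation by $R^{-1}$, the set $Y(T)$ is a $(3\eta,\eta^2)$-two-ends shading of a curve \eqref{eq curves} with direction $y_\theta$, where $\rho=R/\lambda\le\delta^\beta$.

Each $\theta$ occurs in at most $M$ tubes of $\T$, where $M\alpha^2\sim R^{-m/2}\|f\|_{*,R}^2$. So $\T$ contains $\gtrsim R^{-m\beta}M^{-1}\#\T$ tubes with $\delta$-separated directions. Theorem \ref{thm ends}, applied to these tubes, gives
\[
\sum_{T\in\T}\#Y(T)\lesssim R^{O(\beta)}MR^{U/2}\kappa^{-b}\,\#\mathcal X.
\]
By Chebyshev's inequality, at least half of the cubes of $\mathcal X'$ lie in at most
\[
\mu=R^{O(\beta)}MR^{U/2}\kappa^{-b}
\]
shadings. Let $S$ be the union of these cubes. Each point of $S\cap S_k$ lies in at most $\mu$ tubes of $\T_k$. Applying Proposition \ref{prop refined} for each $k$, we get
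\[
\sum_k\int_{S\cap S_k}|F_k|^{p_0}\lesssim R^{1+O(\beta)}\bigl(R^{(U+\nu)/2-m}\kappa^{-b}\|f\|_{*,R}^2\bigr)^{q_0}.
\]
Next, for each cube $Q\subset S\cap S_k$, apply \eqref{eq L2} and \eqref{eq orth} to the tubes of $\T_k$ that meet $Q$. This gives
\[
\sum_k\int_{S\cap S_k}|F_k|^2\lesssim\delta R\sum_{T\in\T}\#Y(T)\,\|f_T\|_2^2\lesssim\kappa R.
\]
Recall that $m-(U+\nu)/2=1/q$. H\"older's inequality, with weights $q/q_0$ and $1-q/q_0$, now yields
\[
\sum_k\int_{S\cap S_k}|F_k|^p\lesssim R^{O(\beta)}\kappa^{1-q/q_0-bq}\|f\|_{*,R}^{p-2}.
\]
The exponent of $\kappa$ is nonnegative by \eqref{eq numerology}. This proves \eqref{eq recursion}, and with it Proposition \ref{prop local} and Theorem \ref{thm minor}.\qed

\section{Local compression for generic definite phases}\label{sec example}

As in \cite{Bo91,MS,GWZ}, the counterexample comes from short pieces of curves that stay close to a submanifold. We show that this submanifold can have about half the dimension of the ambient space. Suppose that $\nabla_x\nabla_y\phi(0)$ is invertible, and define
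\[
P(t)=D''(t)D'(t)^{-1},\qquad S=\tfrac34P(0)^2-\tfrac12D'''(0)D'(0)^{-1}.
\]
Up to normalization, $S$ is the matrix Schwarzian derivative of $D$ at $0$.

\begin{prop}\label{prop example}
Suppose that $S$ has an invariant subspace $W$ of dimension $k$ such that $\dim(W+P(0)W)=2k$. If $a(0)\ne0$ and \eqref{eq main} holds for some $p\ge2$, then $p\ge2+\frac8{4m-k}$.
\end{prop}

\begin{proof}
Use $\hat x=\nabla_y\phi(x,t;0)-\nabla_y\phi(0;0)$ as the space coordinate. The curve $\nabla_y\phi(\x;y)=\nabla_y\phi(0;y)+\omega$ becomes
\[
\hat x(t)=\omega-D(t)y+O(|\omega|^2+|y|^2).
\]
Since $D'$ is invertible, these curves are the solutions near zero of a smooth second order equation, whose linearization is $\hat x''=P(t)\hat x'$. Let $A'=\frac12PA$ and $A(0)=I$, and substitute $\hat x=A(t)\tilde x$. The equation becomes
\[
\tilde x''=S(t)\tilde x+B_t(\tilde x',\tilde x')+O(|\tilde x|^2+|\tilde x||\tilde x'|+|\tilde x'|^3).
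\]
Here $B_t$ is symmetric and bilinear, and $S(t)=A^{-1}(\frac14P^2-\frac12P')A$, so that $S(0)=S$. The further substitution $u=\tilde x-\frac12B_t(\tilde x,\tilde x)$ gives
\begin{equation}\label{eq ODE}
u''=Su+O(|t||u|+|u|^2+|u||u'|+|u'|^3).
\end{equation}

Let $\rho$ be small. Consider the solutions with $u(0),u'(0)\in W$, $|u(0)|\le\rho^2$ and $|u'(0)|\le\rho$. For $|t|\le\rho$ they satisfy $u(t)=u(0)+tu'(0)+O(\rho^4)$. By \eqref{eq ODE} and the invariance of $W$, we have $u''\in W+O(\rho^3)$, and hence $u(t)\in W+O(\rho^5)$. So the $\rho^5$-neighborhoods of these arcs all lie in a set $\Omega$ with
\[
|\Omega|\lesssim\rho\cdot\rho^{2k}\cdot\rho^{5(m-k)}.
\]

The direction $y$ is a smooth function of $(u(0),u'(0))$. Its differential at the origin is
\[
(u,u')\longmapsto-D'(0)^{-1}\bigl(u'+\tfrac12P(0)u\bigr),
\]
which is injective on $W\times W$ by hypothesis. We can therefore choose $N\sim\rho^{-5k}$ of the arcs so that their directions $y_j$ are $\rho^4$-separated. Let $\x_j$ be the initial point of the $j$th arc, and let $T_j$ be the $\rho^5$-neighborhood of that arc. Then $|T_j|\sim\rho^{1+5m}$ and $\sum_j|T_j|\gtrsim\rho^{-2k}|\Omega|$.

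Take $\lambda=\rho^{-9}$ and $f_j(y)=e^{-i\lambda\phi(\x_j;y)}1_{B(y_j,c\rho^4)}(y)$, with $c$ small. For $\x\in T_j$, the function $\phi(\x;\cdot)-\phi(\x_j;\cdot)$ has gradient $O(\rho^5)$ at $y_j$ and Hessian $O(\rho)$. Hence $|T_\lambda f_j|\gtrsim\rho^{4m}$ on $T_j$. Write $p=2+2q$. By the inequalities of Khintchine and H\"older, for some choice of signs the function $f=\sum_j\pm f_j$ satisfies
\[
\|T_\lambda f\|_p^p\gtrsim\rho^{4mp}\int_\Omega\Bigl(\sum_j1_{T_j}\Bigr)^{1+q}\gtrsim N\rho^{4mp+1+5m-2kq},\qquad\|f\|_p^p\sim N\rho^{4m}.
\]
Letting $\rho\to0$ in \eqref{eq main} gives $4mp+1+5m-2kq\ge9(m+1)+4m$. This says that $q\ge4/(4m-k)$.
\end{proof}

\section{Stability analysis and proof of Theorem \ref{thm generic}}\label{sec generic}

The phases for which $\nabla_x\nabla_y\phi(0)$ is invertible form an open dense subset of $\mathbf H$. On this subset, the derivatives of $D$ at $0$ depend continuously on $\phi$. Let $B(t)$ be a symmetric matrix polynomial with $B(0)=0$. Adding $\frac12\langle B(t)y,y\rangle$ to $\phi$ does not change the curves with direction $0$, so it adds $B(t)$ to $D(t)$. An open dense condition on a finite jet of $D$ is therefore an open dense condition on $\phi$.

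\begin{prop}\label{prop dense}
The minor condition defines an open dense subset of $\mathbf H$.
\end{prop}

\begin{proof}
Openness follows from the compactness of the Grassmannian. Let $\mathcal J$ be the space of symmetric matrix polynomials $A(t)$ modulo $t^{2m+1}$. Represent $\Pi$ as the image of an injective map $(V,W):\R^m\to\R^m\times\R^m$. Call $A$ \emph{bad for $\Pi$} if all minors of size $m-r$ of $B(t)=V-A(t)W$ vanish modulo $t^{2m+1}$. We estimate the codimension of this semialgebraic condition for fixed $\Pi$.

Let $k_1\ge\dots\ge k_m\ge0$ be the exponents in the Smith normal form of $B$ over $\R[[t]]$, truncated at $2m+1$. If $A$ is bad, then
\begin{equation}\label{eq Smith}
\sum_{i>r}k_i\ge2m+1.
\end{equation}
Perform Gaussian elimination on the columns of $B$, always taking as pivot an entry of least order. After a permutation of the columns, this gives vectors
\[
u_i=e_i+\sum_{j>i}u_{ij}(t)e_j\qquad\text{with}\qquad Bu_i\equiv0\pmod{t^{k_i}}.
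\]
Subtracting from $u_i$ multiples of $t^{k_i-k_j}u_j$, for $j=i+1,\dots,m$ in turn, we may assume that $u_{ij}$ is a polynomial of degree less than $k_i-k_j$. For a fixed permutation and fixed exponents, the $u_i$ then depend on
\[
\sum_{i<j}(k_i-k_j)=\sum_i(m+1-2i)k_i
\]
real parameters.

Now fix the $u_i$, and put $v_i=Wu_i$ for those $i$ with $k_i\ge1$. These vectors are independent at $t=0$, because $Vu_i(0)=A(0)v_i(0)$ and $(V,W)$ is injective. Complete them to a basis $v_1,\dots,v_m$ of $\R[[t]]^m$. The map $A\mapsto(\langle Av_i,v_j\rangle)_{i,j}$ is a linear automorphism of $\mathcal J$. The congruences $Av_i\equiv Vu_i$ prescribe $\langle Av_i,v_j\rangle$ modulo $t^{k_i}$ for all $i\le j$. So they confine $A$ to an affine subspace of codimension $\sum_i(m+1-i)k_i$.

Letting the $u_i$ vary, we see that the $A$ with the given exponents form a set of codimension at least $\sum_iik_i$. Let $s_h=\#\{i:k_i\ge h\}$. Every integer $s$ satisfies $(s-2r)(s-2r-1)\ge0$, that is, $\frac12s(s+1)\ge(2r+1)(s-r)$. Using \eqref{eq Smith} and $2r+1\ge m/2$, we get
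\[
\sum_iik_i=\sum_{h\ge1}\frac{s_h(s_h+1)}2\ge(2r+1)\sum_{h\ge1}(s_h-r)_+=(2r+1)\sum_{i>r}k_i>m^2.
\]
The Grassmannian has dimension $m^2$. So the $A$ that are bad for some $\Pi$ form a semialgebraic set of positive codimension in $\mathcal J$. This set is invariant under adding a constant symmetric matrix $A_0$, since we may replace $V$ by $V+A_0W$. Hence it is nowhere dense in $\{A(0)=0\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm generic}]
By Theorem \ref{thm minor} and Proposition \ref{prop dense}, part (a) holds on an open dense set. The definite phases form an open and closed subset of $\mathbf H$. For such a phase, $P(0)$ and $S$ are self-adjoint with respect to the definite form $\langle D'(0)^{-1}\cdot,\cdot\rangle$. For fixed $D'(0)$, the map $(D''(0),D'''(0))\mapsto(P(0),S)$ is a homeomorphism onto the set of all pairs of self-adjoint operators.

Let $k=\lfloor m/2\rfloor$. We require that $S$ have simple eigenvalues, and that the span $W$ of the eigenvectors for its $k$ smallest eigenvalues satisfy $\dim(W+P(0)W)=2k$. This is an open condition. It is also dense: for fixed $W$, the second requirement is the nonvanishing of a polynomial in $P(0)$, and it holds when $P(0)$ maps $W$ injectively into its orthogonal complement. Since $4m-k=3m+\lfloor n/2\rfloor$, Proposition \ref{prop example} gives part (b).
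\end{proof}

\section{Proof of Theorem \ref{thm Kakeya}}\label{sec packing}

The local smoothing theorem of \cite{OA}, for which see also \cite{XW}, implies the Kakeya maximal estimate in every dimension; see \cite{Ta} for this implication. We need only the following consequence.

\begin{theorem}\label{thm lines}
Let $d\ge2$, let $O\subset\R^{d-1}$ be a nonempty open set, let $I$ be an interval, and let $\epsilon>0$. There is $c>0$ such that, if $E\subset\R^d$ contains a segment $\{(u+sv,s):s\in I\}$ for every $v\in O$, then $|\mathcal N_\delta(E)|\ge c\delta^\epsilon$ for all $0<\delta<1$.
\end{theorem}

Fix $\phi_0\in\mathbf H$ such that $M=\nabla_x\nabla_y\phi_0(0)$ is invertible. Choose $\eps_1<\eps_0/4$ and an open neighborhood $\mathcal U\subset\mathbf H$ of $\phi_0$ such that, for all $\phi\in\mathcal U$, the matrix $\nabla_x\nabla_y\phi$ is sufficiently close to $M$ on $P_{4\eps_1}$. Countably many such sets $\mathcal U$ cover an open dense subset of $\mathbf H$. So it suffices to prove the theorem for a residual subset of $\mathcal U$, with $\eps_\phi=\eps_1$.

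Call $\phi\in\mathcal U$ \emph{liftable} if there is a polynomial map $X(t;\omega,y)$ such that
\begin{equation}\label{eq liftable}
x=X(t;\nabla_y\phi(x,t;y),y)\ \text{ on }P_{\eps_1},\qquad X(1;\omega,y)=y.
\end{equation}
Thus its Kakeya curves are polynomial, and the continuation of every curve with direction $y$ passes through $(y,1)$.

\begin{lemma}\label{lem liftable}
Liftable phases are dense in $\mathcal U$.
\end{lemma}

\begin{proof}
Let $\phi\in\mathcal U$, and write
\[
\phi=\langle Mx,y\rangle+\phi(x,t;0)+\phi(0,t;y)-\phi(0,t;0)+E.
\]
The function $E$ vanishes when $x=0$ or $y=0$, and its mixed Hessian is small. Its mixed Hessian remains small after we cut it off in $x$ and $y$ at scale $\eps_1$. Cut off the second term in $x$ and the third in $y$. This extends $\phi$ from $P_{3\eps_1}$ to all $x,y\in\R^m$, with $\|\nabla_x\nabla_y\phi-M\|\le\frac12\|M^{-1}\|^{-1}$.

For $|t|\le3\eps_1$ and $0\le\tau\le1$, the function $\phi_\tau=(1-\tau)\langle Mx,y\rangle+\tau\phi$ generates a symplectic diffeomorphism of $\R^{2m}$,
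\[
\chi_{t,\tau}:(\nabla_y\phi_\tau,y)\longmapsto(x,\nabla_x\phi_\tau).
\]
The map $\chi_0=\chi_{t,0}$ is linear and does not depend on $t$. The family $\chi_{t,\tau}\circ\chi_0^{-1}$ is the flow in $\tau$ of a smooth Hamiltonian that depends on $(\tau,t)$.

Fix $k$. Powers of linear forms span the polynomials. So on any compact set we can approximate this Hamiltonian in $C^{k+2}$ by a sum $\sum_ic_i(\tau,t)\ell_i^{d_i}$, with linear forms $\ell_i$ on $\R^{2m}$ and polynomials $c_i$. The Hamiltonian flow of $\ell^d$ preserves $\ell$. Its time-$\vartheta$ map is therefore a symplectic shear
\[
\Sigma(\vartheta):\zeta\longmapsto\zeta+\vartheta\,\ell(\zeta)^{d-1}e,
\]
with a constant vector $e$. Apply the Lie--Trotter product formula to the flow and its variational equations. It shows that $\chi_{t,1}$ is approximated, in $C^k$ on compact sets of $(t,\omega,y)$, by compositions
\[
\tilde\chi_t=\Sigma_1(\vartheta_1(t))\circ\dots\circ\Sigma_N(\vartheta_N(t))\circ\chi_0
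\]
with polynomials $\vartheta_j$.

The shears with $d=2$ are the symplectic transvections, which generate the linear symplectic group. After inserting some of them with $\vartheta_j=0$, we can find numbers $\vartheta_j^*$ for which the composition is $(\omega,y)\mapsto(y,-\omega)$. Replace $\vartheta_j(t)$ by $\vartheta_j(t)+(\vartheta_j^*-\vartheta_j(1))t^L$. For large $L$ this is a small change in $C^k$ on $|t|\le3\eps_1<1$. The first component $X(t;\omega,y)$ of $\tilde\chi_t(\omega,y)$ is now a polynomial with $X(1;\omega,y)=y$.

By the implicit function theorem, on $P_{2\eps_1}$ the equation $\tilde\chi_t(\omega,y)=(x,\xi)$ has a smooth solution $(\omega,\xi)$ that is $C^k$-close to $(\nabla_y\phi,\nabla_x\phi)$. Since $\tilde\chi_t$ is symplectic, the form $\xi\cdot dx+\omega\cdot dy$ is closed for each $t$. Its primitive $\tilde\phi$ with $\tilde\phi(0,t;0)=\phi(0,t;0)$ is $C^k$-close to $\phi$ and satisfies \eqref{eq liftable}. Finally, glue $\tilde\phi$ to the original phase with a fixed cutoff that equals $1$ near $P_{\eps_1}$ and is supported inside $P_{2\eps_1}$.
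\end{proof}

Let $I\subset[-\eps_1,\eps_1]$ be a closed interval, and let $B\subset\{|y|\le\eps_1\}$ be a ball. By an \emph{arc over $I$} with direction $y$ we mean a graph over $I$, contained in $\{|x|\le\eps_1\}$, on which $\nabla_y\phi(\cdot;y)$ is constant. Let $\mathcal G(I,B,j)$ be the set of $\phi\in\mathcal U$ for which there is $\delta<1/j$ with the following property: every set $E$ that contains an arc over $I$ with each direction in $B$ satisfies $|\mathcal N_\delta(E)|\ge\delta^{1/j}$.

\begin{lemma}\label{lem interior}
Every liftable phase is an interior point of $\mathcal G(I,B,j)$.
\end{lemma}

\begin{proof}
Let $\tilde\phi$ be liftable, and let the map $X$ have degree at most $d$ in $t$, where $d\ge1$. Suppose that $E$ is a union of graphs of $X(\cdot;\omega(y),y)$ over $I$, one for each $y\in B$, with $\omega(y)$ in a fixed bounded set. We use the lifting of \cite{Na}. The diffeomorphism $(x,t)\mapsto(s^dx,s)$, where $s=1/(1-t)$, turns these graphs into graphs of polynomials
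\[
s^dX(1-1/s;\omega(y),y)=\sum_{i<d}p_is^i+ys^d
\]
with bounded coefficients. Let $E_1$ be the image of $E$. For $v_1,\dots,v_{d-1}\in\mathbb B$, put $v_0=0$ and $v_d=y$, and consider the line
\[
u_i(s)=p_i-v_i+sv_{i+1}\qquad(0\le i<d)
\]
in $\R^{md+1}$. The submersion $(u,s)\mapsto(\sum_is^iu_i,s)$ maps it onto the graph of the polynomial above. The directions $(v_1,\dots,v_{d-1},y)$ fill an open set. Theorem \ref{thm lines}, applied to a bounded part of the preimage of $E_1$, gives
\[
|\mathcal N_\delta(E)|\ge c\,\delta^{1/(2j)},
\]
with $c$ independent of $E$ and $\delta$.

Fix $\delta<1/j$ so small that $c(\delta/2)^{1/(2j)}\ge\delta^{1/j}$. By \eqref{eq liftable}, an arc on which $\nabla_y\phi(\cdot;y)=\omega$ stays within $O(\|\phi-\tilde\phi\|_{C^1})$ of the graph of $X(\cdot;\omega,y)$. If $\phi$ is close enough to $\tilde\phi$, this distance is less than $\delta/2$, and so $\phi\in\mathcal G(I,B,j)$.
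\end{proof}

By Lemmas \ref{lem liftable} and \ref{lem interior}, the intersection of the sets $\mathcal G(I,B,j)$, over all rational $I$ and $B$ and all $j\ge1$, is residual in $\mathcal U$. Let $\phi$ belong to this intersection, and suppose that a curved Kakeya set associated with $(\phi,\eps_1)$ is covered by compact sets $E_1,E_2,\dots$.

By Baire's theorem, each of its curves has a subarc over a rational interval that lies in a single $E_i$. For fixed $i$ and $I$, the set of directions of arcs over $I$ contained in $E_i$ is closed. These countably many closed sets cover $\{|y|<\eps_1\}$, so one of them contains a rational ball $B$. Since $\phi\in\mathcal G(I,B,j)$ for all $j$, the corresponding $E_i$ has upper Minkowski dimension $n$. The packing dimension is the infimum, over all such covers, of the supremum of the upper Minkowski dimensions of the $E_i$. It therefore equals $n$.\qed

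\end{document}
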